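\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Prescribed Singular Sets for Yang--Mills Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, in any closed Riemannian manifold of dimension $n\ge6$, every nonempty compact subset of a framed closed submanifold of codimension five is the singular set of a Type-I solution of the Yang--Mills flow, after an arbitrarily small smooth conformal change of the metric. No symmetry is assumed, and the Weinkove soliton is the only singularity model that occurs. As a corollary, Cantor sets are singular sets, and the Hausdorff dimensions of Type-I singular sets fill exactly the interval $[0,n-5]$.
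\end{abstract}

\section{Introduction}

\subsection{Background for the Yang--Mills flow}
Consider a Euclidean vector bundle $E$ over a closed Riemannian manifold $(M,g)$ of dimension $n$. A family $A(t)$ of metric connections, with curvatures $F_A$, solves the Yang--Mills flow if
\begin{equation}\label{eq:YM}
\partial_tA=-D_A^*F_A .
\end{equation}
For a smooth solution on $M\times[0,T)$, the \emph{singular set} $\Sigma$ consists of the points that have no neighborhood on which $|F_A|$ stays bounded as $t\to T$. The solution is of \emph{Type I} if $|F_A|\le C/(T-t)$.

There are no finite-time singularities when $n\le4$, by the work of R{\aa}de \cite{Rade}, Struwe \cite{Struwe} and Waldron \cite{Waldron}. For $n\ge5$ they were found by Naito \cite{Naito}, Grotowski \cite{Grotowski} and Gastel \cite{Gastel}. Weinkove \cite{Weinkove} proved that Type-I singularities are modelled on shrinking solitons, and gave explicit examples. His soliton on the trivial rank five bundle over $\RR^5$ is $t\mapsto W_{T-t}$, where
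\begin{equation}\label{eq:W}
W_s(x)=\frac{\sigma_i(x)\,dx^i}{a_*|x|^2+b_*s},\qquad
(\sigma_i)^\mu_\nu(x)=\delta_{i\nu}x^\mu-\delta_{i\mu}x^\nu,
\end{equation}
with $a_*=\sqrt{3/8}$ and $b_*=9-7\sqrt{3/2}>0$.

Donninger and Sch\"orkhuber \cite{DS}, and Glogi\'c and Sch\"orkhuber \cite{GS}, proved that this soliton is stable under equivariant perturbations. Kim and Lee \cite{KL}, whose paper is our starting point, constructed solutions on Euclidean space that converge to it and have no symmetry. Greilhuber and Wallauch \cite{GW} recently showed that its only unstable modes are the translations in time and space.

These results describe the flow near one isolated singular point. Less is known about $\Sigma$ as a set. It is rectifiable with finite $(n-4)$-dimensional measure \cite{HT,KS18,Waldron2}, and Waldron \cite{Waldron2} conjectured that this measure vanishes. For Type-I solutions, dimension reduction gives $\dim\Sigma\le n-5$. In the examples known to us for which $\Sigma$ has been determined, it is a point, or a factor of a Riemannian product. This leaves open whether $\Sigma$ must resemble a finite union of submanifolds, or even have integer dimension.

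\subsection{Singular sets of geometric flows and main theorem}
We prove that for smooth metrics there is no such structure. This is so even for Type-I solutions all of whose singularities are modelled on \eqref{eq:W}.

\begin{theorem}\label{thm:main}
Let $(M,g_0)$ be a closed Riemannian manifold of dimension $n\ge6$. Let $N\subset M$ be a closed embedded submanifold of codimension five with trivial normal bundle, and let $E\to M$ be a Euclidean bundle of rank five that is trivial over $N$. Let $K\subset N$ be any nonempty compact set.

For every sufficiently small $T>0$, there exist $\varphi_T\in C^\infty(M)$ and a smooth solution $A(t)$, $0\le t<T$, of the Yang--Mills flow on $E$ with respect to $e^{2\varphi_T}g_0$, with the following properties.
\begin{enumerate}
\item[(a)] The singular set at time $T$ is exactly $K$.
\item[(b)] The solution is of Type I. At each $z\in K$, its parabolic rescalings converge smoothly, up to gauge, to the product of the Weinkove soliton on $(T_zN)^\perp$ with $T_zN$.
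\item[(c)] The function $\varphi_T$ is supported within distance $C\sqrt T$ of $N$, vanishes to infinite order along $N$, and satisfies $\|\varphi_T\|_{C^m(M,g_0)}\le C_{m,p}T^p$ for all $m,p$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:deturck} contains the quantitative version. The choice $K=N$ is allowed, and gives simultaneous blowup along a submanifold of arbitrary shape. Other choices give the following.

\begin{corollary}\label{cor:dimension}
Let $(M,g_0)$ be closed, of dimension $n\ge6$. Every nonempty compact subset of $\RR^{n-5}$, transported to $M$ by a smooth embedding of $\RR^{n-5}$, is the singular set of a Type-I solution for a metric arbitrarily $C^\infty$-close to $g_0$. The Hausdorff dimensions of the nonempty singular sets of Type-I solutions for such metrics form exactly the interval $[0,n-5]$.
\end{corollary}

Thus already in dimension six the singular set can be a convergent sequence, a segment, or a Cantor set of any dimension in $[0,1]$.

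The model for results of this kind is Simon's construction \cite{Simon} of stable minimal hypersurfaces with an arbitrary closed singular set, for a smooth metric close to the Euclidean one. Liu \cite{Liu} obtained area-minimizing examples in higher codimension. Closest to our statement is the theorem of Tsiamis \cite{Tsiamis}, who prescribes the first singular set of a noncompact mean convex ancient mean curvature flow, again for a nearly Euclidean metric. Chen \cite{Chen} prescribes finite singular sets for mean curvature flow in $\RR^3$, as Merle \cite{Merle} did for the semilinear heat equation.

The constructions in \cite{Simon,Tsiamis} concern one scalar unknown that does not depend on time, namely a graph or an arrival time. The Yang--Mills flow has no such description. It is a time-dependent system, and our only free coefficient is one time-independent function.

\subsection{Comments on the method of proof}
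After rescaling to $T=1$, we place the soliton $W_s$, with $s=1-t+h(z)$, on the normal space at each $z\in N$. Here $h\ge0$ vanishes exactly on $K$. The idea of encoding a blowup set by such a function is known for wave equations; see \cite{CMZ}. Blowup near the product of a self-similar profile with a line was studied for the semilinear heat equation in \cite{MRS}.

In \cite{KL} the unstable modes are finitely many numbers. They are integrated backward from the singular time, which amounts to a choice of initial data. Here they are six functions on $N$ that solve heat equations. Backward integration is then possible only at frequencies below $s^{-1/2}$.

For the higher frequencies we use the metric. A soliton of size $\sqrt s$ feels the conformal factor mainly at distance about $\sqrt s$ from $N$. The radial dependence of a \emph{time-independent} conformal factor therefore acts on the unstable modes as a \emph{time-dependent} force. The two are related by a convolution in $\log s$, which we invert approximately by Wiener's Tauberian theorem. Radial factors control the time translation mode, and first spherical harmonics control the space translations.

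At first this produces only a H\"older continuous metric. However, at distance $r$ from $N$ it involves only frequencies of order at least $1/r$. We show that the solution is smooth in the directions tangent to $N$, and this forces the conformal factor to be smooth and to vanish to infinite order on $N$.

Apart from standard parabolic theory, the proof uses one substantial input, the spectral theorem of the preprint \cite{GW}. The change of metric is essential to the method. We do not decide whether such singular sets occur for a given metric, or for a real analytic one.

\subsection{Organization of the paper}
Section \ref{sec:prelim} sets up the approximate solution and the gauge-fixed equation, and derives a Liouville theorem from \cite{GW}. Section \ref{sec:estimates} constructs an approximate right inverse of the linearized operator and estimates the nonlinear terms. The theorem and its corollary are proved in Section \ref{sec:main}. The Schauder estimate that we use is stated in the appendix.

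\section{Preliminaries}\label{sec:prelim}

\subsection{Formulation of the conformal Yang--Mills de-Turck flow}
Put $k=n-5$, and let $g_N$ be the metric induced on $N$. After multiplying $g_0$ by a constant, we may assume that an orthonormal normal frame gives Fermi coordinates on a tube $B_4\times N$, where $B_4\subset\RR^5$. Let $U=B_3\times N$. We trivialize $E$ over the tube and fix a metric connection $A^0$ on $E$ that is trivial over $U$.

For small $\eps>0$, let $g_\eps=\eps^{-2}g_0$. We work on $M\times[0,1)$. Unless stated otherwise, norms, distances and derivatives $\nabla$ refer to $g_\eps$ and $A^0$, and on $N$ to $\eps^{-2}g_N$. Points of $U$ are written $(x,z)$, where $\eps x$ is the Fermi coordinate. Let $r$ be the distance to $N$, so that $r=|x|$ on $U$. Fix a cutoff $\chi=\chi_0(\eps|x|)$, where $\chi_0=1$ on $[0,1]$ and $\chi_0=0$ on $[2,\infty)$.

Choose finitely many vector fields $Z_i$ spanning $TN$. Extend them to $U$ independently of $x$, and multiply them by a fixed function of $\eps|x|$ that is compactly supported in $U$ and equals one near $\operatorname{supp}\chi$. They act on forms by the Lie derivative, and $Z^I$ denotes a composition of $|I|$ of them. They are independent of $\eps$ and annihilate $x$, $r$ and $\chi$. The tensor $e=g_\eps-|dx|^2-\eps^{-2}g_N$ vanishes along $N$, so on $U$
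\begin{equation}\label{eq:metric}
|Z^Ie|\le C\eps|x|,\qquad |\nabla^jZ^Ie|\le C\eps^j\quad(j\ge1).
\end{equation}
Constants never depend on $\eps$. The letter $\theta$ denotes an arbitrarily small positive exponent. Constants may depend on $\theta$ and on the number of derivatives.

Take a smooth $h_0\ge0$ on $N$ whose zero set is $K$, and put
\[
h=e^{-1/h_0},\qquad s(z,t)=1-t+h(z)\in(0,2].
\]
The function $\sqrt h$ is smooth, and every derivative of $h$ is bounded by $Ch^{1-\theta}$. Hence
\begin{equation}\label{eq:s}
|\nabla\sqrt s|\le C\eps,\qquad |\nabla^jZ^Is|\le C\eps^js^{1-\theta}.
\end{equation}
On $U$ let $R=(s+|x|^2)^{1/2}$ and $\rho=\min\{R,1\}$, and put $\rho=1$ outside $U$. We also use $\hat r=\min\{r,1\}$ and $\dd=\min\{r,\sqrt{1-t}\}$. Note that
\[
\dd\le\hat r\le\rho,\qquad 1-t\le\rho^2,\qquad s\le2\rho^2 .
\]
Our approximate solution is
\[
\hat A=A^0+\chi\,W_{s(z,t)}(x),
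\]
with curvature $\hat F$. From \eqref{eq:W} we have $|\partial_x^i\partial_s^jW_s|\le CR^{-1-i-2j}$.

For the metric $e^{2\varphi}g_\eps$, the codifferential of the curvature is $e^{-2\varphi}(D_A^*F_A-(n-4)\iota_{\nabla\varphi}F_A)$. As in \cite{Struwe,KL}, we add a de-Turck term. We look for $A=\hat A+v$ and a time-independent $\varphi$ such that
\begin{equation}\label{eq:deturck}
\partial_tA+e^{-2\varphi}\big(D_A^*F_A-(n-4)\iota_{\nabla\varphi}F_A\big)+D_A\big(e^{-2\varphi}D_A^*v\big)=0.
\end{equation}
Expanding in $(v,\varphi)$, this becomes
\begin{equation}\label{eq:expanded}
\mc E+\mc Lv-\mc B\varphi+\mc N(v,\varphi)=0,
\end{equation}
where $\mc E=\partial_t\hat A+D_{\hat A}^*\hat F$, $\mc L=\partial_t+\mc H$, and
\begin{align*}
(\mc Hv)_j&=(\nabla_{\hat A}^*\nabla_{\hat A}v)_j+\mathrm{Ric}_{ij}v_i-2[v_i,\hat F_{ij}],\\
\mc B\varphi&=2\varphi\,D_{\hat A}^*\hat F+(n-4)\iota_{\nabla\varphi}\hat F .
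\end{align*}
With $*$ denoting universal contractions, the remainder is
\begin{equation}\label{eq:N}
\begin{split}
\mc N(v,\varphi)={}&e^{-2\varphi}\big(v*\nabla_{\hat A}v+v*v*v+\nabla\varphi*\nabla_{\hat A}v+\nabla\varphi*v*v\big)\\
&+(e^{-2\varphi}-1)\big(\mc Hv-(n-4)\iota_{\nabla\varphi}\hat F\big)+(e^{-2\varphi}-1+2\varphi)D_{\hat A}^*\hat F .
\end{split}
\end{equation}

\subsection{Spectral properties of the linearized operator}
Write $W=W_1$, $F=F_W$ and $\gamma(y)=e^{-|y|^2/4}$ on $\RR^5$. Then
\begin{equation}\label{eq:soliton}
\iota_yW=0,\qquad -2D_W^*F=\iota_yF=\frac{2b_*\sigma_i\,dy^i}{(a_*|y|^2+b_*)^2}.
\end{equation}
In similarity variables, the linearized de-Turck flow at $W$ is generated by
\[
(Lu)_j=\Delta u_j-\tfrac12y\cdot\nabla u_j-\tfrac12u_j+2[W_i,\partial_iu_j]+[W_i,[W_i,u_j]]+2[u_i,F_{ij}],
\]
where $W_i$ denotes here the $i$th component of $W$. On $\mathfrak{so}(5)$-valued one-forms in $L^2(\gamma)$, this operator is self-adjoint with discrete spectrum \cite{KL}.

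\begin{theorem}[Greilhuber--Wallauch {\cite[Theorem 1.1]{GW}}]\label{thm:GW}
The only nonnegative eigenvalues of $L$ are $1$ and $\frac12$. Their multiplicities are one and five.
\end{theorem}

The corresponding orthonormal eigenforms are $\xi_0=c_0\iota_yF$, with eigenvalue $\mu_0=1$, and $\xi_j=c_1\iota_{e_j}F$, with eigenvalue $\mu_j=\frac12$, for $1\le j\le5$. Fix $\lambda\in(0,\frac12]$ such that $L\le-\lambda$ on their orthogonal complement, and set
\[
\alpha=\lambda/2,\qquad J=[\lambda,3\lambda/2].
\]
Every $\beta\in J$ satisfies $\alpha<\beta<2\lambda$ and $\beta\le3/4$. Constants will be uniform in $\beta\in J$.

Define
\[
\Theta_j=\chi\,s^{-\mu_j-1/2}\xi_j(x/\sqrt s),\qquad 0\le j\le5 .
\]
Up to the factor $\chi$, these are constant multiples of $\partial_sW_s$ and $\iota_{e_j}F_{W_s}$. Thus $|\partial_x^i\partial_s^l\Theta_j|\le CR^{-1-2\mu_j-i-2l}$. For a one-form $v$, let $v^\perp$ be its $dx$-part. For such $v$, and for $a:N\times[0,1)\to\RR^6$, define
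\[
\pi_jv(z,t)=\sqrt s\int_{\RR^5}\big\langle(\chi v^\perp)(\sqrt s\,y,z,t),\xi_j(y)\big\rangle\gamma\,dy,
\qquad
\mc Ja=\sum_{j=0}^5s^{\mu_j-1}a_j\Theta_j .
\]
For source terms we use $\Pi f=s\,\pi f$. Orthonormality gives
\begin{equation}\label{eq:PiJ}
|\Pi\mc Ja-a|\le C\eps|a| .
\end{equation}

\begin{lemma}\label{lem:error}
We have $|Z^I\mc E|\le C\eps\rho^{-2-\theta}$ and $|\mc L\Theta_j|\le C\eps\rho^{-3-2\mu_j}$.
\end{lemma}
\begin{proof}
On $U$ both expressions would vanish if $e=0$, $\chi=1$ and $h$ were constant. So each term contains $e$, a derivative of $e$, a derivative of $\chi$, or a derivative of $h$. By \eqref{eq:metric} and $R\le C/\eps$, the terms of the first three kinds in $\mc E$ are $O(\eps R^{-2})$. By \eqref{eq:s}, those of the last kind are $O(\eps R^{-2-\theta})$. The same count applies to $\mc L\Theta_j$, with an additional factor $R^{-2\mu_j}$. Applying $Z^I$ costs a factor $\rho^{-\theta}$ at most. Outside $U$ we have $|\mc E|\le C\eps^3$ and $Z_i=0$.
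\end{proof}

By the \emph{model problem} we mean the case of the Euclidean space $\RR^5\times\RR^k$, with $\chi=1$ and $s=s_0-t$, on a time interval $(t_-,0)$. Here $s_0\ge0$ and $-\infty\le t_-<0$.

\begin{lemma}\label{lem:Liouville}
In the model problem, let $v$ be a continuous weak solution of $\mc Lv+2\mc J\pi v=f$ with
\begin{equation}\label{eq:modelbound}
|v|+\sqrt s\,|\nabla v|\le Cs^{(\beta-1)/2},\qquad\beta\in J .
\end{equation}
Assume that $|f|\le C(1+|x|^{-1})$ locally uniformly in $(z,t)$, and that $v(\cdot,t_-)=0$ if $t_-$ is finite. If $\pi f=0$, then $\pi v=0$. If $f=0$, then $v=0$.
\end{lemma}
\begin{proof}
Let $u(y,z,t)=\sqrt s\,v(\sqrt s\,y,z,t)$. In these variables $\mc L$ becomes $\partial_t-\Delta_z-s^{-1}L$. On the $dz$-components, $L$ acts without its curvature term. Since $\iota_yW=0$, it satisfies $\langle Lu,u\rangle_\gamma=-\|\nabla_Wu\|_\gamma^2-\frac12\|u\|_\gamma^2$ on those components.

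Suppose that $\pi f=0$. Testing against $\xi_j\gamma$ shows that $a_j=\pi_jv$ solves
\[
(\partial_t-\Delta_z)a_j+(2-\mu_j)s^{-1}a_j=0 .
\]
Hence $s^{\mu_j-2}a_j$ is caloric. It is bounded by $Cs^{\mu_j-2+\beta/2}$, so either it vanishes initially or it tends to zero uniformly as $t\to-\infty$. By the maximum principle, $a_j=0$.

If $f=0$, it follows that $\mc Lv=0$, so $v$ is smooth with bounded derivatives on compact time intervals. Also $u$ is orthogonal to every $\xi_j$. Therefore $H(z,t)=\|u(\cdot,z,t)\|_\gamma^2$ satisfies $(\partial_t-\Delta_z)H\le-2\lambda H/s$. The function $s^{-2\lambda}H$ is subcaloric and is bounded by $Cs^{\beta-2\lambda}$. The same argument gives $H=0$.
\end{proof}

\section{Estimates for the conformal Yang--Mills de-Turck flow}\label{sec:estimates}

\subsection{Functional spaces}
The function $\rho$ is Lipschitz for the parabolic distance, uniformly in $\eps$. For $p\in M\times[0,1)$, let $Q_p$ be the backward parabolic cylinder of radius $c\rho(p)$ at $p$, intersected with $\{t\ge0\}$. We fix $c$ so small that $\rho$ varies by at most a factor of two on the cylinder of twice this radius. With $\rho=\rho(p)$, put
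\[
|G|_{\alpha,p}=\sup_{Q_p}|G|+\rho^\alpha[G]_{\alpha;Q_p},\qquad
|v|_{1+\alpha,p}=\sup_{Q_p}|v|+\rho|\nabla v|_{\alpha,p}+\rho^{1+\alpha}\langle v\rangle_{Q_p}.
\]
Here $[\,\cdot\,]_\alpha$ is the parabolic H\"older seminorm, and $\langle\,\cdot\,\rangle$ is the H\"older seminorm of exponent $(1+\alpha)/2$ in time.

For $\beta\in J$, we define Banach spaces of perturbations, sources and conformal factors by
\begin{align*}
\|v\|_{X_\beta}&=\sup_p\rho^{1-\beta}|v|_{1+\alpha,p},\\
\|f\|_{Y_\beta}&=\inf_{f=f_0+\dv G}\Big(\sup\rho^{2+\alpha-\beta}\dd^{1-\alpha}|f_0|+\sup_p\rho^{2-\beta}|G|_{\alpha,p}\Big),\\
\|\varphi\|_{P_\beta}&=\sup_{M\setminus N}\hat r^{-\beta}\big(|\varphi|+\hat r|\nabla\varphi|\big).
\end{align*}
Elements of $Y_\beta$ are distributions. This space contains all functions bounded by $\rho^{\beta-3}$, and $\nabla^2$ maps $X_\beta$ into it. Elements of $P_\beta$ are independent of time and $\beta$-H\"older, and
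\begin{equation}\label{eq:P}
|\varphi|_{\alpha,p}\le C\rho^\beta\|\varphi\|_{P_\beta},\qquad
|\nabla\varphi|\le\rho^{\beta-\alpha}\dd^{\alpha-1}\|\varphi\|_{P_\beta}.
\end{equation}
The identity $\psi\dv G=\dv(\psi G)-\nabla\psi\cdot G$ gives
\begin{equation}\label{eq:multiplier}
\|\psi f\|_{Y_\beta}\le C\Big(\sup_p|\psi|_{\alpha,p}+\sup\rho^\alpha\dd^{1-\alpha}|\nabla\psi|\Big)\|f\|_{Y_\beta}.
\end{equation}

For functions $a:N\times[0,1)\to\RR^6$ we use three norms:
\begin{align*}
\|a\|_{V^0_\beta}&=\sup s^{-\beta/2}|a|,\\
\|a\|_{V^1_\beta}&=\|a\|_{V^0_\beta}+\sup s^{(1-\beta)/2}|\nabla a|+\sup\frac{|a(z,t)-a(z,t')|}{|t-t'|^{\beta/2}},\\
\|a\|_{V^2_\beta}&=\|a\|_{V^0_\beta}+[a]_\beta,\qquad [a]_\beta=\sup\big(s^{(1-\beta)/2}|\nabla a|+s^{(2-\beta)/2}|\nabla^2a|\big).
\end{align*}
Elements of $V^1_\beta$ are also required to vanish at $t=0$.

By \eqref{eq:s}, a tangential derivative costs an arbitrarily small power of $s$. In particular,
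\begin{equation}\label{eq:loss}
\text{multiplication by } Z^Is/s \text{ is bounded from } V^i_\beta \text{ to } V^i_{\beta'} \text{ whenever } \beta'<\beta .
\end{equation}
We call a linear operator $\mc T$ between two of these scales of spaces \emph{tame} if the following hold uniformly in $\eps$:
\begin{itemize}
\item $\mc T$ is bounded from index $\beta$ to index $\beta$;
\item every iterated commutator of $\mc T$ with the $Z_i$ is bounded from index $\beta$ to index $\beta'$, whenever $\beta'<\beta$.
\end{itemize}
Sums and compositions of tame operators are tame.

\begin{lemma}\label{lem:basic}
The operators
\[
\mc H:X\to Y,\qquad \mc B:P\to Y,\qquad \Pi\mc B:P\to V^0,\qquad \mc J:V^0\to Y
\]
are tame. So is $\pi:X\to V^1$, on the forms that vanish at $t=0$. Moreover, $\|\pi v\|_{V^0_\beta}\le C\sup\rho^{1-\beta}|v|$.
\end{lemma}
\begin{proof}
The operator $\mc H$ has the form $c_2\nabla^2+c_1\nabla+c_0$, with $|c_2|+|\nabla c_2|\le C$, $|c_1|\le C\rho^{-1}$ and $|c_0|\le C\rho^{-2}$. Its commutators have the same form, with an additional factor $\rho^{-\theta}$ in the last two bounds. Next, for $\varphi$ and $a$ of norm one,
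\begin{equation}\label{eq:BJ}
|\mc B\varphi|\le C\hat r^{\beta-1}\rho^{-2},\qquad |\mc Ja|\le Cs^{(\beta-1)/2}R^{-2}.
\end{equation}
Both right sides are at most $C\rho^{\beta-2-\alpha}\dd^{\alpha-1}$. Integrating the first against the Gaussian gives $|\Pi\mc B\varphi|\le Cs^{\beta/2}$. For the commutators, these bounds acquire a factor $\rho^{-\theta}$ or $s^{-\theta}$.

We have $\pi_jv=\int\langle\chi v^\perp,s^{-2}(\xi_j\gamma)(x/\sqrt s)\rangle\,dx$, and the kernel has $L^1$ norm $C\sqrt s$. The bounds for $\pi v$ and $\nabla\pi v$ follow from $\rho^2\ge s/2$. If $0<t-t'\le s(z,t)$, then
\[
|\pi v(z,t)-\pi v(z,t')|\le Cs^{(\beta-1)/2}(t-t')^{1/2}\|v\|_{X_\beta}\le C(t-t')^{\beta/2}\|v\|_{X_\beta}.
\]
For larger $t-t'$, the last bound follows from the bound on $|\pi v|$. Finally, $[Z_i,\pi]$ is $Z_is/s$ times the operator obtained by applying $s\partial_s$ to the kernel. This kernel is of the same type, so \eqref{eq:loss} applies, and we can iterate.
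\end{proof}

\subsection{Estimates for the damped equation}
Adding $2\mc J\pi$ to $\mc L$ turns the six unstable modes into stable ones. We prove the resulting estimates by compactness, using the following rescaling.

Let $\eps_i\to0$ and $\beta_i\to\beta$. Take points $(z_i,t_i)$ and scales $\ell_i\le\sqrt2$ with $s(z_i,t_i)\le2\ell_i^2$. Dilate parabolically by $\ell_i^{-1}$ about $(0,z_i,t_i)$. Multiply the components of perturbations by $\ell_i^{1-\beta_i}$, and those of sources by $\ell_i^{3-\beta_i}$.

The metrics converge to the Euclidean one. The rescaled function $\sqrt h/\ell_i$ has Lipschitz constant $O(\eps_i)$, so along a subsequence $s/\ell_i^2\to s_0-t$. Thus the equation converges to the model problem, with $t_-=-\lim t_i/\ell_i^2$. If $v_i$ is bounded in $X_{\beta_i}$, a subsequence converges together with its gradient, locally uniformly for $t<0$, to a limit satisfying \eqref{eq:modelbound}. The rescaled $\pi v_i$ converge as well, by dominated convergence.

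\begin{lemma}\label{lem:damped}
For small $\eps$ and every $f\in Y_\beta$, there is a unique $v=\mc Gf\in X_\beta$ with
\[
\mc Lv+2\mc J\pi v=f,\qquad v(\cdot,0)=0 .
\]
The operator $\mc G:Y\to X$ is tame.
\end{lemma}
\begin{proof}
On $M\times[0,t_*]$ with $t_*<1$, the coefficients are smooth, and $\mc J\pi$ is bounded on $C^0$ at each time. Linear parabolic theory gives a unique solution of class $C^{1+\alpha}$. Apply Theorem \ref{thm:Schauder} at scale $\rho$, and regard $2\mc J\pi v$ as a source. By Lemma \ref{lem:basic},
\begin{equation}\label{eq:apriori}
\|v\|_{X_\beta}\le C\big(\sup\rho^{1-\beta}|v|+\|f\|_{Y_\beta}\big)
\end{equation}
on $M\times[0,t_*]$, with $C$ independent of $t_*$.

We claim that $\sup\rho^{1-\beta}|v|\le C\|f\|_{Y_\beta}$ for small $\eps$. Otherwise there are $\eps_i\to0$, exponents $\beta_i$, and solutions $v_i$ on such time intervals, with
\[
\|f_i\|_{Y_{\beta_i}}\to0,\qquad \sup\rho^{1-\beta_i}|v_i|=1 .
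\]
Let the supremum be attained at $p_i$, at time $t_i$, and put $\ell_i=\rho(p_i)$. By \eqref{eq:apriori}, the rescaled forms are equicontinuous on the rescaled cylinders $Q_{p_i}$. Since $v_i(\cdot,0)=0$, the ratio $t_i/\ell_i^2$ is bounded below, and every limit is nonzero near the limit of $p_i$.

Suppose first that $r(p_i)/\ell_i$ is bounded along a subsequence. Rescaling about the nearest point of $N$ gives a nonzero solution of the model problem with $f=0$. This contradicts Lemma \ref{lem:Liouville}.

Otherwise $\ell_i=1$ and $r(p_i)\to\infty$. Near $p_i$ the connections $\hat A$ converge to the trivial one in suitable gauges, and $\mc J\pi v_i\to0$ by \eqref{eq:BJ}. The limit is a bounded nonzero solution of the heat equation on $\RR^n$ with zero initial data, which is impossible. This proves the claim, so $\mc G$ is bounded.

If $Z_if$ also belongs to the scale $Y$, difference quotients along the flow of $Z_i$ show that $Z_iv$ is of class $C^{1+\alpha}$ for $t\le t_*$. Differentiating the equation and using uniqueness, we obtain
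\[
[Z_i,\mc G]=-\mc G\,[Z_i,\mc H+2\mc J\pi]\,\mc G .
\]
Tameness follows by iteration and Lemma \ref{lem:basic}.
\end{proof}

The next lemma says that the stable part of $\mc B\varphi$ hardly excites the unstable modes.

\begin{lemma}\label{lem:triangular}
The norm of $\pi\mc G(\mc B-\mc J\Pi\mc B):P_\beta\to V^0_\beta$ tends to zero as $\eps\to0$, uniformly in $\beta\in J$.
\end{lemma}
\begin{proof}
Suppose not. Then there are $\eps_i\to0$ and $\varphi_i$ of norm one such that $f_i=\mc B\varphi_i-\mc J\Pi\mc B\varphi_i$ and $v_i=\mc Gf_i$ satisfy $s^{-\beta_i/2}|\pi v_i|\ge c>0$ at some $(z_i,t_i)$. Rescale with $\ell_i=s(z_i,t_i)^{1/2}$.

The $v_i$ are bounded in $X_{\beta_i}$ and the $\pi v_i$ in $V^1_{\beta_i}$. Hence $t_-<0$, and the limit $v$ has $\pi v\not\equiv0$. By \eqref{eq:BJ}, the rescaled sources are bounded by $C(1+|x|^{-1})$, locally uniformly in $(z,t)$. A subsequence converges weakly in $L^2_{\rm loc}$ to some $f$. By \eqref{eq:PiJ} we have $\|\Pi f_i\|_{V^0_{\beta_i}}\le C\eps_i$, so $\pi f=0$. This contradicts Lemma \ref{lem:Liouville}.
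\end{proof}

\subsection{Estimates for the unstable modes}
We now remove the damping term. It has the form $\mc Ja$, and we split $a$ into low and high frequencies.

Let $\Phi$ be a real Schwartz function on $\RR^k$ whose Fourier transform equals one near the origin, and let $\Phi_\ell=\ell^{-k}\Phi(\cdot/\ell)$. Take a partition of unity $\{\zeta_i\}$ subordinate to coordinate balls of $N$, and cutoffs $\tilde\zeta_i$ in these balls that equal one near $\operatorname{supp}\zeta_i$. For $0<\ell\le1$, put $S_\ell a=\sum_i\tilde\zeta_i\,\Phi_\ell*(\zeta_ia)$. All moments of $\Phi$ of positive order vanish, so Taylor's formula gives
\begin{equation}\label{eq:Taylor}
|Z^I(\ell\partial_\ell)^j(a-S_\ell a)|\le C\ell^p\|a\|_{C^{|I|+p}(N,g_N)}\qquad\text{for all }I,j,p .
\end{equation}
Given $\Lambda\ge1$ with $\eps\Lambda\le\frac12$, define
\[
a^\flat(z,t)=\big(S_\ell\,a(\cdot,t)\big)(z)\Big|_{\ell=\eps\Lambda\sqrt{s(z,t)}},\qquad a^\sharp=a-a^\flat .
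\]

\begin{lemma}\label{lem:smoothing}
The map $a\mapsto a^\flat$ is tame from $V^1$ to $V^1$ and from $V^1$ to $V^2$. With $C$ independent of $\Lambda$,
\[
\|a^\flat\|_{V^1_\beta}\le C\|a\|_{V^1_\beta},\qquad [a^\flat]_\beta\le C\Lambda^{-1}\|a\|_{V^1_\beta}.
\]
\end{lemma}
\begin{proof}
Consider finite sums of kernels $\ell^{-k}\Psi(z,z',(z-z')/\ell)$, where $\Psi$ is smooth, compactly supported in a coordinate ball in its first two variables, and Schwartz in the third. This class contains the kernel of $S_\ell$ and is preserved by $\ell\partial_\ell$. It is also preserved by commutation with $Z_i$, because $Z_i(z)-Z_i(z')$ is a smooth matrix applied to $z-z'$.

Let $\|a\|_{V^1_\beta}=1$. Since $\sqrt h$ is Lipschitz and $\ell\le\sqrt{s(z,t)}$, we have
\[
\sqrt{s(z',t)}\le C\sqrt{s(z,t)}\,\big(1+|z-z'|/\ell\big).
\]
So every operator of the class takes $a$ to a function bounded by $Cs^{\beta/2}$. A derivative $\nabla$ falling on the kernel costs $C\eps/\ell=C/(\Lambda\sqrt s)$. By \eqref{eq:s}, a derivative falling on $\ell$ costs $C\eps/\sqrt s$, which is no larger. This gives the bound for $[a^\flat]_\beta$.

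If $0<t-t'\le s$, the change of $a$ contributes $C(t-t')^{\beta/2}$ to the time difference of $a^\flat$, and the change of $\ell$ contributes $Cs^{\beta/2-1}(t-t')$. For larger $t-t'$ we use the bound on $|a^\flat|$. The commutators are operators of the same class, multiplied by polynomials in the quotients $Z^Is/s$. Tameness follows from \eqref{eq:loss}.
\end{proof}

The low frequencies are integrated backward in time. Define
\[
\mc Ia=\sum_jb_j\Theta_j,\qquad b_j(z,t)=-\int_t^1s(z,t')^{\mu_j-1}a_j(z,t')\,dt' .
\]

\begin{lemma}\label{lem:low}
The operators $\mc I:V^2\to X$ and $\mc L\mc I-\mc J:V^2\to Y$ are tame, and
\[
\|\mc L\mc Ia-\mc Ja\|_{Y_\beta}\le C\big(\eps\|a\|_{V^0_\beta}+[a]_\beta\big).
\]
\end{lemma}
\begin{proof}
We drop the index $j$. Put $q=s^{\mu-1}a$, $\delta=\eps\|a\|_{V^0_\beta}+[a]_\beta$, and
\[
\nu=\mu-\tfrac12+\tfrac12(\beta-\alpha)>0 .
\]
By \eqref{eq:s}, $|\nabla^iq|\le C\delta s^{\mu-1+(\beta-i)/2}$ for $i=1,2$. For points $z_1,z_2$ at distance $D\le C$, we claim that
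\[
|\nabla q(z_1,t')-\nabla q(z_2,t')|\le C\delta D^\alpha\big(s(z_1,t')^{\nu-1}+s(z_2,t')^{\nu-1}\big).
\]
If $D\le\sqrt{s(z_1,t')}$, then $s$ is comparable to $s(z_1,t')$ between the two points, and we use the bound on $\nabla^2q$. Otherwise $\sqrt s\le2D$ at both points, and we use the bound on $\nabla q$.

Since $\nu>0$, we may integrate in $t'$. For time differences we use
\[
|s^{\nu+\tau}-s'^{\,\nu+\tau}|\le C|s-s'|^\tau\max\{s,s'\}^\nu,\qquad \tau=\tfrac\alpha2,\ \tfrac{1+\alpha}2 .
\]
As $s\le C\rho^2$ on $Q_p$, the result is
\[
|b|_{1+\alpha,p}\le C\rho^{2\mu+\beta}\|a\|_{V^2_\beta},\qquad
|\nabla b|_{\alpha,p}\le C\delta\rho^{2\mu+\beta-1}.
\]
Together with $|\Theta|_{1+\alpha,p}\le C\rho^{-1-2\mu}$, the first bound shows that $\mc I$ is bounded. Next, $\partial_tb=q$, so
\[
\mc L(b\Theta)-q\Theta=b\,\mc L\Theta-\dv(\nabla b\otimes\Theta)+\nabla b\cdot(\nabla\Theta-2\nabla_{\hat A}\Theta).
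\]
The stated estimate follows from the second bound, from $|b|\le C\rho^{2\mu+\beta}\|a\|_{V^0_\beta}$, and from Lemma \ref{lem:error}.

A commutator multiplies $a$ by a polynomial in the $Z^Is/s$ and replaces $\Theta$ by some $Z^I\Theta$. Each of these loses an arbitrarily small weight, so $\mc I$ is tame. The same holds for $\mc L\mc Ia-\mc Ja=\sum_jb_j\partial_t\Theta_j+\mc H\mc Ia$.
\end{proof}

The high frequencies are cancelled by the metric. Given $\psi_0,\dots,\psi_5\in C_c^\infty(\RR^5\setminus\{0\})$, define the time-independent function
\begin{equation}\label{eq:C}
\mc Ca(x,z)=\sum_j\int_0^1\psi_j\Big(\frac{x}{\sqrt{s(z,t')}}\Big)\,a_j(z,t')\,\frac{dt'}{s(z,t')} .
\end{equation}
It is supported in a region $|x|\le C$, on which $\chi=1$ for small $\eps$.

\begin{lemma}\label{lem:control}
For every $\eta\in(0,1)$, there are functions $\psi_j$ and numbers $\beta_\infty<\beta_0$ in $J$, independent of $\eps$, such that $\mc C:V^1\to P$ is tame and
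\[
\|a+\Pi\mc B\mc Ca\|_{V^0_\beta}\le\big(C\eta^{\lambda/2}+C_\eta\eps\big)\|a\|_{V^1_\beta}
\qquad\text{for }\beta\in[\beta_\infty,\beta_0].
\]
The constant $C$ is independent of $\eta$.
\end{lemma}
\begin{proof}
Only times with $s$ comparable to $|x|^2$ contribute to \eqref{eq:C}. Hence $\mc C$ is bounded for any choice of the $\psi_j$. Its commutators have the same form, with other functions $\psi_j$ and with factors $Z^Is/s$. So $\mc C$ is tame.

\emph{Step 1: the response of the unstable modes.} On $\{\chi=1\}$ let
\[
\mc B_0\varphi=2\varphi\,D^*_{W_s}F_{W_s}+(n-4)\iota_{\nabla_x\varphi}F_{W_s},
\]
computed on each Euclidean normal slice. By \eqref{eq:metric}, \eqref{eq:s} and Lemma \ref{lem:error},
\[
|\mc B\varphi-\mc B_0\varphi|\le C\eps\hat r^{\beta-1}\rho^{-2}\|\varphi\|_{P_\beta}.
\]
We may therefore replace $\mc B$ by $\mc B_0$, at the cost of the term $C_\eta\eps$.

Define the symmetric tensor $\mathsf S(V,V')=\langle\iota_VF,\iota_{V'}F\rangle$ on $\RR^5$, and the vector fields $V_0=c_0y$ and $V_j=c_1e_j$. By \eqref{eq:soliton} and integration by parts,
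\begin{equation}\label{eq:kappa}
\Pi_j\mc B_0\varphi=\int_{\RR^5}\varphi(\sqrt s\,y,z)\kappa_j(y)\,dy,\qquad
\kappa_j=-(n-4)\dv(\gamma\mathsf SV_j)-\gamma\mathsf S(y,V_j).
\end{equation}
We check that no $\kappa_j$ vanishes identically. Write $y=\varrho\omega$ with $|\omega|=1$. By equivariance, $\mathsf S$ has an eigenvalue $\mathsf s_1(\varrho)$ on $\omega$ and an eigenvalue $\mathsf s_2(\varrho)$ on $\omega^\perp$. The function $\kappa_0$ is radial, and $\int\kappa_0=-c_0\int|\iota_yF|^2\gamma\ne0$. For $j\ge1$,
\[
\kappa_j=-c_1\gamma\,\omega_j\Big[(n-4)\Big(\mathsf s_1'+\frac{4(\mathsf s_1-\mathsf s_2)}{\varrho}\Big)+\frac{6-n}{2}\,\varrho\,\mathsf s_1\Big].
\]
By \eqref{eq:soliton}, $\mathsf s_1$ is a constant multiple of $(a_*\varrho^2+b_*)^{-4}$. On the other hand,
\begin{equation}\label{eq:F23}
|F_{23}(\varrho e_1)|=\sqrt2\,\frac{(2a_*-1)\varrho^2+2b_*}{(a_*\varrho^2+b_*)^2},\qquad 2a_*>1,
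\end{equation}
so $\mathsf s_2\ge c\varrho^{-4}$ for large $\varrho$. The term containing $\mathsf s_2$ dominates at infinity, and $\kappa_j\not\equiv0$.

\emph{Step 2: the choice of $\psi_j$.} Put $\omega_0=1$ and take $\psi_j(y)=p_j(\log|y|^2)\,\omega_j$, with $p_j\in C_c^\infty(\RR)$. By orthogonality on the sphere,
\[
\int_{\RR^5}\psi_j(e^{-u/2}y)\kappa_i(y)\,dy=\delta_{ij}m_j(u),\qquad m_j(u)=\int_\RR p_j(w-u)\Gamma_j(w)\,dw,
\]
where
\[
\Gamma_j(w)=\tfrac12e^{5w/2}\int_{S^4}\kappa_j(e^{w/2}\omega)\,\omega_j\,d\omega .
\]
The transform $\int\Gamma_j(w)e^{\zeta w}dw$ is holomorphic for $\operatorname{Re}\zeta>-5/2$, and is not identically zero by Step 1. Its zeros are thus countable. Choose $\beta_\infty$ in the interior of $J$ so that none of the six transforms vanishes on the line $\operatorname{Re}\zeta=\beta_\infty/2$.

The integrable function $\Gamma_j(w)e^{\beta_\infty w/2}$ then has nowhere vanishing Fourier transform. By Wiener's theorem \cite[Chapter 9]{Rudin}, its translates span a dense subspace of $L^1(\RR)$. Consequently its convolutions with functions in $C_c^\infty(\RR)$ are dense. These convolutions are exactly the functions $m_j(u)e^{\beta_\infty u/2}$. We can therefore choose $p_j$ so that
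\begin{equation}\label{eq:Wiener}
\int_\RR\big|m_j(u)+\eta^{-1}\mathbf 1_{[0,\eta]}(u)\big|\,e^{\beta u/2}\,du<\eta
\end{equation}
for $\beta=\beta_\infty$. By dominated convergence, this persists on some interval $[\beta_\infty,\beta_0]$.

\emph{Step 3: conclusion.} Let $\|a\|_{V^1_\beta}=1$ and fix $z$. Regard $a(z,\cdot)$ as a function $\tilde a$ of $s\in(h(z),1+h(z)]$, and extend it by zero. Then $|\tilde a(s)|\le s^{\beta/2}$. Since $a(z,0)=0$, the function $\tilde a$ is $\beta/2$-H\"older on $(h(z),\infty)$. Substituting $s(z,t')=se^u$ in \eqref{eq:C} and \eqref{eq:kappa} gives
\[
\Pi_j\mc B_0\mc Ca=\int_\RR\tilde a_j(se^u)\,m_j(u)\,du .
\]
By \eqref{eq:Wiener},
\[
|a_j+\Pi_j\mc B_0\mc Ca|\le\eta s^{\beta/2}+\sup_{0\le u\le\eta}|\tilde a_j(se^u)-\tilde a_j(s)|\le C\eta^{\lambda/2}s^{\beta/2}.\qedhere
\]
\end{proof}

We now combine these operators. For $f\in Y_\beta$, set
\begin{equation}\label{eq:R}
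\begin{gathered}
v_1=\mc Gf,\qquad a=2\pi v_1,\qquad v_2=\mc Ia^\flat,\qquad \varphi=\mc Ca^\sharp,\\
v_3=\mc G(\mc B\varphi-\mc J\Pi\mc B\varphi),\qquad \mc Rf=(v_1+v_2+v_3,\varphi).
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:inverse}
One can fix $\Lambda$ and $\eta$ so that the following holds for small $\eps$. The operator $\mc R:Y\to X\times P$ is tame, and $(v,\varphi)=\mc Rf$ satisfies
\[
\mc Lv-\mc B\varphi=f+\mc Kf,
\]
where $\mc K$ is tame and has norm at most $\frac14$ on $Y_\beta$ for every $\beta\in[\beta_\infty,\beta_0]$.
\end{proposition}
\begin{proof}
We have $\mc Lv_1=f-\mc Ja$ and $\mc Lv_3-\mc B\varphi=-\mc J\Pi\mc B\varphi-2\mc J\pi v_3$. Hence
\[
\mc Kf=(\mc L\mc I-\mc J)a^\flat-\mc J\big(a^\sharp+\Pi\mc B\mc Ca^\sharp\big)-2\mc J\pi v_3 .
\]
All the operators involved are tame. The norms of $a$, $a^\flat$ and $a^\sharp$ in $V^1_\beta$ are at most $C\|f\|_{Y_\beta}$, with $C$ independent of $\Lambda$ and $\eta$. Lemmas \ref{lem:triangular}--\ref{lem:control} therefore give
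\[
\|\mc K\|\le C\big(\eps+\Lambda^{-1}+\eta^{\lambda/2}\big)+C_\eta\,o(1)\qquad\text{as }\eps\to0 .
\]
Choose first $\Lambda$ large and $\eta$ small, and then $\eps$ small.
\end{proof}

\subsection{Nonlinear estimates}
From now on $\Lambda$ and $\eta$ are fixed. Choose a strictly decreasing sequence $\beta_0>\beta_1>\cdots$ in $(\beta_\infty,\beta_0]$. On each scale of spaces, define
\[
\|f\|_m=\max_{|I|\le m}\|Z^If\|_{\beta_{|I|}},
\]
where the subscript on the right is the index of the space.

Let $\mc T$ be tame, and let $\|\mc T\|$ be the supremum of its norms over $\beta\in[\beta_\infty,\beta_0]$. The difference $Z^I\mc Tf-\mc TZ^If$ is a sum of iterated commutators applied to $Z^{I'}f$, with $|I'|<|I|$. Hence
\begin{equation}\label{eq:tame}
\|\mc Tf\|_m\le\|\mc T\|\,\|f\|_m+C_m\|f\|_{m-1}\qquad(m\ge1).
\end{equation}
The leading constant does not depend on $m$. The same is true for the nonlinear term.

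\begin{lemma}\label{lem:nonlinear}
Let $w=(v,\varphi)$ and $w'$ satisfy $\|w\|_0,\|w'\|_0\le1$. Then, with $C$ independent of $m\ge1$,
\begin{align*}
\|\mc N(w)-\mc N(w')\|_0&\le C(\|w\|_0+\|w'\|_0)\|w-w'\|_0,\\
\|\mc N(w)\|_m&\le C\|w\|_0\|w\|_m+C_m(1+\|w\|_{m-1})^{m+2}\|w\|_{m-1}.
\end{align*}
\end{lemma}
\begin{proof}
Each term of \eqref{eq:N} is an entire function of $\varphi$ times one of
\begin{gather*}
v*\nabla_{\hat A}v,\qquad v*v*v,\qquad \varphi^2D_{\hat A}^*\hat F,\\
\nabla\varphi*\nabla_{\hat A}v,\qquad \nabla\varphi*v*v,\qquad \varphi\,\nabla\varphi*\hat F,\qquad \varphi\,\mc Hv .
\end{gather*}
Regard these as multilinear maps, and insert arguments of norm one in $X_\lambda$ or $P_\lambda$. The first three are bounded by $C\rho^{2\lambda-3}$. By \eqref{eq:P}, the next three are bounded by $C\rho^{2\lambda-2-\alpha}\dd^{\alpha-1}$. In the last one, we write $\varphi\Delta v=\dv(\varphi\nabla v)-\nabla\varphi\cdot\nabla v$ and note that $|\varphi\nabla v|_{\alpha,p}\le C\rho^{2\lambda-2}$.

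Since $2\lambda>\max J$, all these maps take values in $Y_\beta$ for every $\beta\in J$, with a uniform bound. They remain bounded when $Z^I$ falls on their coefficients, which costs $\rho^{-\theta}$. By \eqref{eq:P} and \eqref{eq:multiplier}, the entire functions of $\varphi$ and the functions $Z^I\varphi$ are multipliers on $Y_\beta$. The first inequality follows.

For the second, apply the Leibniz rule. The number of terms in which all of $Z^I$ falls on one occurrence of $v$ or $\varphi$ is bounded independently of $I$, and each of them is at most $C\|w\|_0\|w\|_m$. Every other term is a product of at most $m+3$ factors controlled by $\|w\|_{m-1}$.
\end{proof}

\section{Main theorem}\label{sec:main}

\begin{theorem}\label{thm:deturck}
For every sufficiently small $\eps$, equation \eqref{eq:deturck} has a solution with $\varphi$ smooth on $M$ and $v$ smooth on $M\times[0,1)$, such that $\|v\|_{X_{\beta_0}}\le C\eps$. In the Fermi coordinate $x'=\eps x$ of $g_0$, the function $\varphi$ is supported in $\{|x'|\le C\eps\}$ and satisfies
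\begin{equation}\label{eq:flat}
|\partial_{x'}^jZ^I\varphi|\le C_{j,I,p}|x'|^p\qquad\text{for all }j,I,p .
\end{equation}
\end{theorem}
\begin{proof}
\emph{Existence.} By Proposition \ref{prop:inverse}, the pair $\mc Rf$ solves \eqref{eq:expanded} if $f$ is a fixed point of
\[
\mc F(f)=-\mc E-\mc Kf-\mc N(\mc Rf).
\]
Since $\beta_0\le3/4$, Lemma \ref{lem:error} gives $\|\mc E\|_m\le C_m\eps$ for all $m$. By Lemma \ref{lem:nonlinear}, for small $\eps$ the map $\mc F$ preserves the ball $\{\|f\|_0\le2C_0\eps\}$ and has Lipschitz constant at most $\frac12$ there. The iterates $f_0=0$, $f_{i+1}=\mc F(f_i)$ converge in $Y_{\beta_0}$ to a fixed point $f$. Let $(v,\varphi)=\mc Rf$.

\emph{Tangential regularity.} We claim that $\sup_i\|f_i\|_m\le C_m'\eps$ for every $m$. Assume this for $m-1$. By \eqref{eq:tame} and Lemma \ref{lem:nonlinear},
\[
\|f_{i+1}\|_m\le\big(\tfrac14+C\eps\big)\|f_i\|_m+C_m''\eps ,
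\]
where $C$ is independent of $m$. One smallness condition on $\eps$ makes the bracket at most $\frac12$ for all $m$, and the claim follows by induction.

The functions $2\pi\mc Gf_i$ converge uniformly to $a=2\pi\mc Gf$, and they obey the same bounds. By the Arzel\`a--Ascoli theorem, $a(\cdot,t)$ is smooth, and
\begin{equation}\label{eq:asmooth}
\sup_{t}\|a(\cdot,t)\|_{C^m(N,g_N)}\le C_m\eps\qquad\text{for all }m .
\end{equation}

\emph{Smoothness of the metric.} Apply \eqref{eq:Taylor} with $\ell=\eps\Lambda\sqrt s$. Derivatives of $\ell$ produce factors $Z^Is/s=O(s^{-\theta})$, which we absorb by increasing $p$. Thus
\[
|Z^Ia^\sharp|\le C_{I,p}(\eps\sqrt s)^p\qquad\text{for all }I,p .
\]
In \eqref{eq:C}, $\sqrt s$ is comparable to $|x|$. Hence $\varphi=\mc Ca^\sharp$ satisfies $|\partial_x^jZ^I\varphi|\le C\eps^p|x|^{p-j}$, that is, $|\partial_{x'}^jZ^I\varphi|\le C|x'|^{p-j}$. This proves \eqref{eq:flat}. In particular, $\varphi$ is smooth across $N$. Its support lies in $\{|x|\le C\}$.

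\emph{Smoothness of the connection.} By \eqref{eq:R}, $v(\cdot,0)=\sum_jb_j(\cdot,0)\Theta_j$, where $b_j$ is formed from $a^\flat$. By \eqref{eq:Taylor} and \eqref{eq:asmooth}, $|Z^I(s^{\mu_j-1}a_j^\flat)|\le C(1-t)^{-3/4}$. So $b_j(\cdot,0)$ and $v(\cdot,0)$ are smooth. Now \eqref{eq:deturck} is a semilinear parabolic system with smooth coefficients and principal part $\partial_t+e^{-2\varphi}\nabla^*\nabla$. Its $C^{1+\alpha}$ solution $v$ is smooth on $M\times[0,1)$, by Schauder theory.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $T=\eps^2$, and take $A=\hat A+v$ and $\varphi_T=\varphi$ from Theorem \ref{thm:deturck}. Property (c) follows from \eqref{eq:flat} and the bound on the support.

Put $\varpi=e^{-2\varphi}D_A^*v$, and solve $\partial_tS=\varpi S$ with $S(0)=\mathrm{Id}$. Then
\[
\partial_t(S^*A)=S^{-1}(\partial_tA+D_A\varpi)S .
\]
So $S^*A$ solves the Yang--Mills flow for $e^{2\varphi}g_\eps$ on $[0,1)$. After multiplying time by $\eps^2$, it solves the flow for $e^{2\varphi}g_0$ on $[0,T)$. Properties (a) and (b) may be checked on $A$.

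We have
\[
|\hat F|\le C\rho^{-2},\qquad |F_A-\hat F|\le C\eps\rho^{\beta_0-2}.
\]
Since $\rho^2\ge1-t$, the solution is of Type I. Near a point outside $K$, the function $\rho$ is bounded below uniformly in $t$, so the curvature stays bounded. At $z\in K$ we have $\rho^2=1-t$, and $(1-t)|F_A|(z,t)\to|F_W(0)|$. This limit is nonzero by \eqref{eq:F23}. Hence the singular set is $K$.

Finally, dilate by $\ell^{-1}$ about $(z,1)$, where $z\in K$ and $\ell\to0$. Since $h$ vanishes to infinite order at $z$, the rescalings of $\hat A$ converge smoothly to $W_{-t}(x)$ on $\RR^5\times\RR^k\times(-\infty,0)$. The rescalings of $v$ are $O(\ell^{\beta_0})$ in $C^{1+\alpha}$ on compact sets. By parabolic regularity they tend to zero smoothly, and so do the rescalings of $\varpi$. This proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dimension}]
Take $E$ trivial, and let $N$ be a standard sphere $S^{n-5}$ in a coordinate ball. Its normal bundle is trivial, and $\RR^{n-5}$ embeds in it by stereographic projection. Theorem \ref{thm:main} gives the first assertion. Since $\RR^{n-5}$ has compact subsets of every dimension in $[0,n-5]$, all these dimensions occur.

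The upper bound is the usual dimension reduction, which we recall. Consider any Type-I solution. By the monotonicity formula and $\epsilon$-regularity (\cite{Hamilton,HT}; see also \cite[Section 3]{KS18}), the Gaussian density $\vartheta(p)$ at time $T$ exists, is upper semicontinuous, and is positive on $\Sigma$. By \cite{Weinkove}, rescalings at $p\in\Sigma$ subconverge smoothly, up to gauge, to a soliton $B$ with $|F_B|\le C/|t|$. The Type-I bound lets the Gaussian integrals pass to the limit, so $B$ has density $\vartheta(p)$ and is not flat.

Suppose that $\liminf\vartheta(p_i)\ge\vartheta(p)$ and that the rescaled points $p_i$ converge to $q$. The monotone quantity of $B$ centered at $q$ is at least $\vartheta(p)$, and it tends to $\vartheta(p)$ at large scales. It is therefore constant. So $B$ satisfies the soliton equation centered at both $0$ and $q$, and subtracting gives $\iota_qF_B=0$.

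The vectors $q$ with $\iota_qF_B=0$ form a subspace, and $B$ is pulled back from its orthogonal complement $\RR^m$. A soliton with bounded curvature on $\RR^m$ satisfies \cite{CZ,KS16}
\[
\int_{\RR^m}\big(|y|^2-2(m-4)\big)|F_B|^2e^{-|y|^2/4}\,dy=0
\]
at time $-1$, which forces $m\ge5$. Thus, at all small scales, the points near $p$ of density almost $\vartheta(p)$ lie close to a plane of dimension $n-5$. The Federer--Almgren covering argument \cite{White} gives $\dim\Sigma\le n-5$.
\end{proof}

\appendix
\section{Parabolic Schauder estimates}
Let $0<t_0\le1$ and $Q=B_1\times[-t_0,0]\subset\RR^n\times\RR$. We consider vector-valued weak solutions of
\[
\partial_tv-\partial_i(g^{ij}\partial_jv)+c_1\cdot\nabla v+c_0v=f_0+\dv G .
\]
The scalar coefficients $g^{ij}$ are uniformly elliptic and bounded in $C^1$, and the matrices $c_0,c_1$ are bounded.

\begin{theorem}\label{thm:Schauder}
Let $v\in C^{1+\alpha}(Q)$ be such a solution, with $v(\cdot,-t_0)=0$ if $t_0<1$. Suppose that
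\[
\int_{Q\cap Q'}|f_0|\le H\ell^{\,n+1+\alpha}
\]
for every parabolic cylinder $Q'$ of radius $\ell\le1$. Then
\[
\|v\|_{C^{1+\alpha}(Q\cap(B_{1/2}\times[-1/4,0]))}\le C\big(\|v\|_{C^0(Q)}+H+\|G\|_{C^\alpha(Q)}\big),
\]
where the norms are parabolic, and $C$ depends only on the dimensions, $\alpha$ and the bounds for the coefficients.
\end{theorem}

For scalar equations this is the divergence form Schauder estimate, in the interior and at the initial time; see \cite[Chapter IV]{Lieberman}. The system is coupled only through lower order terms, which are absorbed by interpolation. The theorem applies to sources in $Y_\beta$ because $\dd^{\alpha-1}\le r^{\alpha-1}+(1-t)^{(\alpha-1)/2}$, and the integral of the right side over a cylinder of radius $\ell\le1$ is at most $C\ell^{\,n+1+\alpha}$.

\end{document}
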